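\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bDelta}{\boldsymbol{\Delta}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\mc}{\mathcal}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\OEE}{\mathcal{O}_{\mathcal{E}}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\PS}{\mathrm{PS}}
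\newcommand{\la}{\mathrm{la}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\cont}{\mathrm{cont}}
\newcommand{\ps}{\mathrm{ps}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Res}{Res}

\title{The $p$-adic Langlands correspondence for $\GL_2(\QQ_p)$ with coefficients in a local field of characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The boundary of the eigencurve carries Galois representations with coefficients in local fields $L$ of characteristic $p$. Porat asked whether there is a $p$-adic Langlands correspondence for such coefficients.

We show that there is one, for every prime $p$. We classify the irreducible admissible unitary $L$-Banach representations of $\GL_2(\QQ_p)$ with a central character. To every rank two $(\varphi,\Gamma)$-module over the Robba ring of $L$ we attach an admissible locally analytic representation which determines it. The Jacquet module of this representation computes the triangulations, and the representation is irreducible exactly when there are none.

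As an application, for odd $p$ we prove that an irreducible pro-modular representation $\Gal(\overline{\QQ}/\QQ)\to\GL_2(L)$ has finite slope if and only if it is trianguline at $p$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $L$ be a local field of characteristic $p$. The subject of this article is the relation between representations of $G=\GL_2(\QQ_p)$ on topological $L$-vector spaces and two-dimensional Galois representations over $L$. The results are stated in \S\ref{subsec:main}. We first describe an elementary fact behind the proofs, and then the question which the results answer.

\subsection{Motivation from an example}\label{subsec:example}

A function $\phi:\ZZ_p\to L$ is called locally analytic if its Mahler expansion $\sum_j a_j\binom{x}{j}$ satisfies $\val(a_j)\ge sj-C$ for some $s>0$ and $C$. In characteristic $p$, the function $\binom{x}{j}$ with $j<p^n$ depends only on $x$ modulo $p^n$. Hence
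\begin{equation}\label{eq:holder}
\val(\phi(x)-\phi(y))\ge sp^n-C\qquad\text{if }x\equiv y \bmod p^n .
\end{equation}
Berger and Rozensztajn showed that estimates of this kind characterize locally analytic functions (\cite{BR22}).

A $U_p$-eigenvector of slope $h$ produces a finitely additive measure $\mu$ on $\ZZ_p$ with $\val\mu(i+p^nZ_p)\ge -hn$. With $p$-adic coefficients, the Riemann sums $\sum_i\phi(i)\mu(i+p^n\ZZ_p)$ need not converge once $h\ge 1$. This is the source of the small slope conditions in the $p$-adic theory. Over $L$, by (\ref{eq:holder}), they converge for every $h$. So although no Lie algebra action is available in characteristic $p$, approximation by step functions is much more accurate there. We use it in several places where the $p$-adic theory differentiates.

\subsection{Motivation from the Langlands program}

With coefficients in a finite extension of $\QQ_p$, the $p$-adic Langlands program for $\GL_2$ contains the following three results.

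1. Irreducible admissible unitary Banach representations of $G$ are classified by Galois representations (\cite{Col10,Pas13,CDP14}).

2. Rank two $(\varphi,\Gamma)$-modules over the Robba ring give locally analytic representations of $G$ (\cite{Col10,CD14,Col16}). Triangulations are detected by the Jacquet module, and lead to extensions of principal series (\cite{Col14,Dos14,LXZ12}).

3. Under hypotheses on the residual representation, the Galois representations on the eigencurve are characterized by being trianguline at $p$ (\cite{Kis03,Eme11}).

Coefficients in $L$ entered the subject with the extended eigencurve of Andreatta--Iovita--Pilloni and Johansson--Newton (\cite{AIP18,JN19}). Porat then developed locally analytic representation theory in mixed characteristic, and asked whether 1--3 hold over $L$ (\cite[Question 1.2]{Por25}).

The progress so far concerns 3, and is due to Bellovin. For odd $p$ she proved that the characteristic $p$ points of the extended eigencurve are trianguline (\cite{Bel24a}). She obtained a converse by patching, assuming that $p\ge5$, that the representation is unramified outside $p$, that its parameters are regular and that its residual image is large (\cite{Bel24b}). Berger and Rozensztajn suggested in \cite[\S3.4]{BR22} that their theory should have applications to the local correspondence. We know of no earlier version of 1 or 2 over $L$.

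\subsection{The main results}\label{subsec:main}

We give a positive answer to the three parts of Porat's question. All representations of $G$ are assumed to have a central character, and we allow finite extensions of $L$ throughout. To a two-dimensional representation $V$ of $\Gal_{\QQ_p}$ over $L$ we attach an admissible unitary Banach representation $\Pi(V)$ and a $(\varphi,\Gamma)$-module $\Delta(V)$ over the Robba ring $\R$ of $L$. An irreducible Banach representation is called ordinary if it is a subquotient of a unitary principal series.

\begin{theorem}[Theorem \ref{thm:banach}]\label{intro:banach}
The map $V\mapsto\Pi(V)$ is a bijection from the irreducible two-dimensional representations of $\Gal_{\QQ_p}$ to the irreducible admissible unitary Banach representations of $G$ which are not ordinary.
\end{theorem}

The next theorem is the main one. We write $\PS(\delta_1,\delta_2)$ for the locally analytic principal series and $J_\delta$ for the $\delta$-eigenspace of the Jacquet module, see \S\ref{subsec:ps}.

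\begin{theorem}[Theorem \ref{thm:la}]\label{intro:la}
To every $(\varphi,\Gamma)$-module $\Delta$ of rank two over $\R$ is attached an admissible locally analytic representation $\Pi(\Delta)$ of $G$, with the following properties.

1. $\Pi(\Delta)\cong\Pi(\Delta')$ if and only if $\Delta\cong\Delta'$.

2. $\Pi(\Delta(V))=\Pi(V)^{\la}$, and this space is dense in $\Pi(V)$.

3. For every character $\delta$ of $\QQ_p^\times$,
$$J_\delta(\Pi(\Delta))\cong\Hom_{\varphi,\Gamma}(\R(\delta),\Delta).$$

4. $\Pi(\Delta)$ is irreducible if and only if $\Delta$ is not trianguline.

5. If $\Delta$ is a nonsplit extension of $\R(\delta_2)$ by $\R(\delta_1)$ with $\val\delta_1(p)\neq\val\delta_2(p)$, then $\Pi(\Delta)$ is the unique nonsplit extension
$$0\to\PS(\delta_1,\delta_2)\to\Pi(\Delta)\to\PS(\delta_2,\delta_1)\to0,$$
and the two outer terms are irreducible.
\end{theorem}

Both theorems hold for all $p$. Part 5 covers $\Delta(V)$ whenever $V$ is irreducible and trianguline.

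Now let $\rho:\Gal_\QQ\to\GL_2(L)$ be irreducible and unramified almost everywhere, and let $\rho_p$ be its restriction to $\Gal_{\QQ_p}$. We call $\rho$ pro-modular if it comes from a point of a big Hecke algebra. We say that it has finite slope if it occurs in the finite slope part of overconvergent cohomology. If $\rho$ is not a twist of a representation with finite image, this means that a twist of $\rho$ lies on the extended eigencurve (Remark \ref{rem:eigencurve}).

\begin{theorem}[Theorem \ref{thm:global}]\label{intro:global}
Let $p$ be odd. Then $\rho$ has finite slope if and only if it is pro-modular and $\Delta(\rho_p)$ is trianguline.
\end{theorem}

There is no hypothesis on the residual representation $\bar\rho$ here. Known cases of pro-modularity give the following Fontaine--Mazur type statement, in which $\chi$ is the mod $p$ cyclotomic character.

\begin{corollary}\label{intro:cor}
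Let $p$ be odd and let $\rho$ be odd. Assume one of the following.

(a) $\bar\rho|_{\Gal_{\QQ(\zeta_p)}}$ is irreducible, and $\bar\rho_p^{\,\mathrm{ss}}$ is not a twist of $1\oplus1$ or $1\oplus\chi$.

(b) $\bar\rho^{\,\mathrm{ss}}=\chi_1\oplus\chi_2$, and $\chi_1\chi_2^{-1}|_{\Gal_{\QQ_p}}\neq\chi^{\pm1}$.

\noindent Then $\rho$ has finite slope if and only if $\Delta(\rho_p)$ is trianguline.
\end{corollary}

In contrast with \cite{Bel24b}, this allows ramification away from $p$, all parameters, the prime $3$, and reducible $\bar\rho$.

\begin{remark}
We take from characteristic $0$ certain statements about torsion objects, recalled in \S\ref{sec:reminders}, and Pan's local-global compatibility. The classification in Theorem \ref{intro:banach} follows the strategy of Pa\v{s}k\=unas. The main work lies in Theorem \ref{intro:la}. We recover $\Delta(V)$, with its overconvergent structure, from the dual of $\Pi(V)$ by inverting the variable $X$ of the upper unipotent subgroup and completing. The idea of obtaining $(\varphi,\Gamma)$-modules by such a microlocalization comes from the mod $p$ theory of \cite{BHHMS}, and the use of graded rings comes from \cite{ST03}. The argument also reproves the overconvergence of $V$, which is a case of \cite{Bel23}. The absence of critical points in characteristic $p$ was first observed, on the Galois side, in \cite{Bel24a}.
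\end{remark}

\subsection{Further directions}

We do not show that every irreducible admissible locally analytic representation of infinite dimension is a constituent of some $\Pi(\Delta)$. We also work over a field, so we do not address the categorical correspondence proposed in \cite[Question 1.3]{Por25}. A version of \S\ref{sec:micro} over pseudorigid bases would be a first step towards it.

\subsection{Structure of the article}

The results we quote are collected in \S\ref{sec:reminders}. Locally analytic vectors and principal series are studied in \S\ref{sec:la}. The estimates which produce $\Delta(V)$ occupy \S\ref{sec:micro}. The local theorems are proved in \S\ref{sec:local} and the global ones in \S\ref{sec:global}.

\subsection{Notation and conventions}

1. We write $L=k((\varpi))$ and $\OO=k[[\varpi]]$, with $k$ finite and $\val(\varpi)=1$. We replace $L$ by a finite extension, possibly inseparable, whenever convenient. Accordingly ``irreducible'' means topologically irreducible over every finite extension, and ``trianguline'' means trianguline over some finite extension. Maps, characters and cocycles are continuous. The letter $C$ denotes a constant which may change from line to line.

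2. Let $K=\GL_2(\ZZ_p)$ and $K_n=1+p^nM_2(\ZZ_p)$. Let $B$ and $\bar B$ be the upper and lower triangular subgroups of $G$. Put
$$u(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\quad \bar u(c)=\begin{pmatrix}1&0\\c&1\end{pmatrix},\quad a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad w=\begin{pmatrix}0&1\\1&0\end{pmatrix},$$
and $t=a(p)$, $\tau=wt$. Let $I\subset K$ be the Iwahori subgroup which stabilizes $\ZZ_p\subset\PP^1=\PP^1(\QQ_p)$. The element $\tau$ exchanges $\ZZ_p$ and its complement, and $\tau^2=p$.

3. Class field theory is normalized so that the cyclotomic character is $\varepsilon(x)=x|x|$. Its reduction is $\chi$. Over a finite extension of $L$, every character of $\QQ_p^\times$ is a square times a $k$-valued character. Our statements are compatible with twisting, so in \S\S\ref{sec:reminders}--\ref{sec:local} we assume that the central character $\omega$ is $k$-valued. Rank two objects then have determinant $\omega\chi$, and pairs $(\delta_1,\delta_2)$ satisfy $\delta_1\delta_2=\omega\chi$.

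4. We write $M^*$ for the continuous $L$-valued dual of $M$, and $M^\vee=M^*\otimes(\omega\circ\det)$. If $M$ has central character $\omega$ then so does $M^\vee$. For $\OO$-modules, a bar denotes reduction modulo $\varpi$.

\section{Brief reminders on $(\varphi,\Gamma)$-modules and torsion representations}\label{sec:reminders}

\subsection{The Robba ring}

For $s>0$ put $\val_s(\sum a_jX^j)=\inf_j(\val(a_j)+js)$. Let $\R_s$ be the Banach ring of Laurent series over $L$ which converge on the circle $\val(X)=s$. Put $\R^{(0,r]}=\bigcap_{0<s\le r}\R_s$ and $\R=\bigcup_r\R^{(0,r]}$, and let $\R^+\subset\R$ be the subring of power series. Let $\OEE=k((X))[[\varpi]]$, and let $\OEE^\dagger$ be the subring of elements with $\val_s>-\infty$ for some $s$.

These rings carry the $\OO$-linear operators $\varphi(X)=X^p$ and $\sigma_y(X)=(1+X)^y-1$, for $y\in\Gamma=\ZZ_p^\times$. A $(\varphi,\Gamma)$-module has the usual left inverse $\psi$ of $\varphi$, and each of its elements satisfies
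\begin{equation}\label{eq:psi}
z=\sum_{i=0}^{p^n-1}(1+X)^i\varphi^n\psi^n((1+X)^{-i}z).
\end{equation}
The module $\R(\delta)$ has a basis on which $\varphi$ and $\sigma_y$ act by $\delta(p)$ and $\delta(y)$.

Let $\mc{C}^{\la}(\ZZ_p)$ be the space of functions considered in \S\ref{subsec:example}. The locally constant functions are dense in it, since they include the $\binom{x}{j}$. The Amice transform identifies its dual with $\R^+$. The formula $\phi_f(x)=\mathrm{res}(f(1+X)^{-x-1}dX)$ identifies $\R/\R^+$ with $\mc{C}^{\la}(\ZZ_p)$, and $\phi_{\psi f}(x)=\phi_f(px)$.

Fontaine's equivalence, applied modulo each $\varpi^a$, identifies representations $V_0$ of $\Gal_{\QQ_p}$ on finite free $\OO$-modules with free \'etale $(\varphi,\Gamma)$-modules $D(V_0)$ over $\OEE$. Kedlaya's slope theory allows coefficient fields of characteristic $p$ (\cite[Theorems 1.6.5 and 1.7.1]{Ked08}). It says that every $\varphi$-module over $\R$ has a slope filtration, and that the semistable ones of slope $0$ are equivalent to \'etale $\varphi$-modules over $\OEE^\dagger[1/\varpi]$. In particular every $(\varphi,\Gamma)$-module of rank one is some $\R(\delta)$. A module of rank two is either a twist of an \'etale module, or is \emph{unstable}, that is, an extension of $\R(\delta_2)$ by $\R(\delta_1)$ with $\val\delta_1(p)<\val\delta_2(p)$.

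\begin{lemma}\label{lem:robba}
1. An \'etale $\varphi$-module over $\OEE$ has at most one descent to $\OEE^\dagger$.

2. A nonzero morphism $\R(\delta)\to\R(\delta')$ is an isomorphism, and then $\delta=\delta'$.

3. If $\delta_1(p)\ne\delta_2(p)$ then $\dim\Ext^1(\R(\delta_2),\R(\delta_1))\le1$.
\end{lemma}

\begin{proof}
1. It suffices to show that a vector $z$ over $\OEE$ with $\varphi(z)=\Phi z$, where $\Phi$ is a matrix over $\OEE^\dagger$, has entries in $\OEE^\dagger$. If $d_a$ is the $X$-adic valuation of $z$ modulo $\varpi^a$, then $pd_a\ge d_a-Ca$. So $d_a\ge-Ca$, as required.

2. An eigenvector of $\varphi$ in $\R$ lies in $\bigcap_n\varphi^n(\R)=L$.

3. Put $\alpha=\delta_1(p)/\delta_2(p)$. The operator $\alpha\varphi-1$ is bijective on $\R^+=L\oplus X\R^+$, by a geometric series on the second summand. In the same way, using (\ref{eq:holder}) for functions vanishing at $0$, the operator $\alpha-\psi=\psi(\alpha\varphi-1)$ is bijective on $\mc{C}^{\la}(\ZZ_p)$. So $\alpha\varphi-1$ is injective on $\R$, with cokernel $\mc{C}^{\la}(\ZZ_p)^{\psi=0}=\mc{C}^{\la}(\ZZ_p^\times)$. Therefore $\Ext^1$ embeds into the $\Gamma$-invariants of a twist of $\mc{C}^{\la}(\ZZ_p^\times)$, and these form a line.
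\end{proof}

\subsection{Colmez's sheaf}

Let $\zeta$ be the Teichm\"uller lift of $\omega$ to $W(k)$.

\begin{theorem}[{\cite[\S\S II.1, II.3]{Col10}, \cite{CDP14,CDP15}}]\label{thm:colmez}
1. There is an exact functor $D\mapsto D\boxtimes\PP^1=D\oplus\tau D$ from \'etale $(\varphi,\Gamma)$-modules over $W(k)((X))$ killed by a power of $p$ to continuous representations of $G$ with central character $\zeta$. The group $I$ preserves both summands. On $D$ the elements $u(b)$, $a(y)$, $t$ act by $(1+X)^b$, $\sigma_y$, $\varphi$, for $b\in\ZZ_p$ and $y\in\ZZ_p^\times$. The projection $\Res$ onto $D$ satisfies $\Res\circ t^{-1}=\psi\circ\Res$. For $g\in I$ and $z\in D$,
\begin{equation}\label{eq:riemann}
gz=\lim_{m\to\infty}\sum_{i=0}^{p^m-1}g_i\,u(i)t^m\,\psi^m((1+X)^{-i}z),
\end{equation}
where $g_i\in B(\ZZ_p)$ is defined by $gu(i)\in g_iu(i)\bar u(\QQ_p)$. As a map of $\ZZ_p$, the element $g_i$ is the affine map tangent to $g$ at $i$.

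2. Suppose that $D=D(T/p^a)$, where $T$ is a lattice in a two-dimensional representation with determinant $\zeta\varepsilon$ over a finite extension of $W(k)[1/p]$. Then $D\boxtimes\PP^1$ has a $G$-stable compact open subgroup.
\end{theorem}

For $D$ free over $\OEE$ we put $D\boxtimes\PP^1=\varprojlim_a(D/\varpi^a)\boxtimes\PP^1$. We write $X$ for the operator $u(1)-1$ on any representation of $G$.

\subsection{Blocks}

Let $\mathfrak{C}$ be the category of Pontryagin duals, twisted by $\zeta\circ\det$, of the smooth locally admissible representations of $G$ on torsion $W(k)$-modules with central character $\zeta$. Colmez's functor $\check{\mathbf V}$ from $\mathfrak C$ to compact $\Gal_{\QQ_p}$-modules is exact and commutes with inverse limits. It takes objects of finite length to finite modules, and the only irreducible objects it kills are the finite ones. For $N$ of finite length there is a natural $G$-equivariant map
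\begin{equation}\label{eq:montreal}
N\to D(\check{\mathbf V}(N))\boxtimes\PP^1,
\end{equation}
and the image of its composite with $\Res$ generates $D(\check{\mathbf V}(N))$. See \cite[Chapitre IV]{Col10} and \cite[Chapitre III]{CD14}.

The category $\mathfrak C$ is a product of blocks. We enlarge $k$ so that the finitely many blocks under consideration are absolutely indecomposable. Each of them then corresponds to a semisimple two-dimensional residual representation. Let $R^{\ps}$ be its pseudodeformation ring with determinant $\zeta\varepsilon$, and let $T$ be the universal trace.

\begin{theorem}[{\cite{Pas13}, \cite[Theorems 1.2 and 1.3]{PT21}}]\label{thm:pt}
The ring $R^{\ps}$ acts functorially on the objects of the block. There is an $R^{\ps}$-linear equivalence $N\mapsto\mathsf{m}(N)$ from the block to the compact modules over a finite $R^{\ps}$-algebra. For $\sigma\in\Gal_{\QQ_p}$ we have $T(\sigma)=\sigma+\zeta\varepsilon(\sigma)\sigma^{-1}$ on $\check{\mathbf V}(N)$.
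\end{theorem}

\begin{lemma}\label{lem:specialize}
Let $N$ lie in a block, and let $A\subset\mathrm{End}(N)$ be a compact commutative noetherian ring over which $\mathsf{m}(N)$ is finite. Let $x:A\to\OO$ be a homomorphism of $W(k)$-algebras, and let $N_x$ be the maximal $\varpi$-torsion free quotient of $N\widehat\otimes_{A,x}\OO$. Then $N_x\neq0$, and $N_x/\varpi$ has finite length.
\end{lemma}

\begin{proof}
The module $\mathsf{m}(N_x)$ is the torsion free quotient of $\mathsf{m}(N)\otimes_A\OO$. It has finite rank. The rank is positive because $\mathsf{m}(N)$ is a finite faithful $A$-module.
\end{proof}

\section{Locally analytic representations in characteristic $p$}\label{sec:la}

In this section we describe the locally analytic vectors of an admissible representation, and then study maps from principal series and extensions between them.

\subsection{Locally analytic vectors}

\begin{definition}
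Let $\Pi$ be a Banach representation of $G$, with a $K$-invariant valuation. A vector $v$ is locally analytic if there are $s>0$ and $C$ such that
$$\val((g-1)v)\ge sp^n-C\qquad\text{for all }n\ge1,\ g\in K_n.$$
For fixed $s$ these vectors form a Banach space, and $\Pi^{\la}$ is the inductive limit of these spaces.
\end{definition}

These are the super-H\"older vectors of \cite{BR24}. By the Mahler theorem proved there, they are the locally analytic vectors of \cite{Po24,Por25}. A locally analytic representation is a continuous representation on a space of compact type in which every vector satisfies such an estimate in one of the Banach steps. We call it admissible if its dual is finitely generated over the distribution algebra $\mc{D}^{\la}(K,L)$. This is the strong form of admissibility.

Let $q\ge p^2$ be a power of $p$. Let $G_0\subset\SL_2(\ZZ_p)$ be the uniform subgroup with ordered basis
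$$h_1=u(q),\qquad h_2=\bar u(pq),\qquad h_3=\mathrm{diag}(1+pq,(1+pq)^{-1}).$$
Conjugation by $\tau$ exchanges $h_1$ and $h_2$ and inverts $h_3$. Put $b_i=h_i-1$, so that $b_1=X^q$. Let $\nn$ be the maximal ideal of $k[[G_0]]$. The associated graded ring is the polynomial ring $k[b_1,b_2,b_3]$ (\cite[Chapter 7]{DDMS}). Put $\Lambda=\OO[[G_0]]=k[[G_0]][[\varpi]]$.

If $g\in G_0^{p^n}$ then $g-1\in\nn^{p^n}$, and such elements generate an ideal which contains $\nn^{3p^n}$. Since the center acts through $\omega$, a vector $v$ is therefore locally analytic if and only if
\begin{equation}\label{eq:nadic}
\val(\nn^jv)\ge sj-C\quad\text{for some $s>0$, some $C$ and all }j.
\end{equation}

\begin{lemma}\label{lem:findim}
On a finite dimensional representation of $G_0$, the elements $u(p^n)$ and $\bar u(p^n)$ act trivially for large $n$. On a finite dimensional representation of $G$, the group $\SL_2(\QQ_p)$ acts trivially.
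\end{lemma}

\begin{proof}
The element $h_1$ is conjugate to its $(1+pq)^2$-th power, so its eigenvalues are roots of unity. In characteristic $p$ this implies that it has finite order. The same holds for $h_2$. For a representation of $G$, use that the kernel is normal.
\end{proof}

\subsection{Orthogonal bases}

By Schikhof duality, an admissible Banach representation is the dual of a finitely generated $\varpi$-torsion free $\Lambda$-module $M$, and its closed $G_0$-stable subspaces correspond to the saturated submodules of $M$. Since $\Lambda$ is noetherian, morphisms between admissible Banach representations have closed image.

Let $M$ be any compact $\varpi$-torsion free $\Lambda$-module. Suppose that $\bar M$ has a decreasing separated $\ZZ$-filtration by open subspaces, whose degree function satisfies $\deg(b_ix)\ge\deg(x)+q$. Let $S\subset M$ be finite. A \emph{monomial basis} is a family of elements $\epsilon_\beta$ of the form $b^\alpha m$, with $m\in S$, such that $\bar\epsilon_\beta$ has degree $d_\beta=q|\alpha|+\deg\bar m$ and the symbols of the $\bar\epsilon_\beta$ form a $k$-basis of $\mathrm{gr}\,\bar M$. If a monomial basis exists then $M=\prod_\beta\OO\epsilon_\beta$, so $M$ is finitely generated. Conversely, a finitely generated $M$ has one for the rescaled $\nn$-adic filtration. Put
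$$\nu_s\Big(\sum a_\beta\epsilon_\beta\Big)=\inf_\beta(\val(a_\beta)+sd_\beta).$$
Let $M_s$ be the completion of $M[1/\varpi]$ for $\nu_s$, and let $M_{\rig}=\varprojlim_{s\to0}M_s$. This is a nuclear Fr\'echet space, and its bounded subsets are relatively compact.

\begin{lemma}\label{lem:basis}
For all sufficiently small $s$, we have $\nu_s(\lambda x)\ge\nu_s(x)+qjs$ for all $\lambda\in\nn^j$ and $x\in M$.
\end{lemma}

\begin{proof}
Let $F=\Lambda^S$, with the valuation $\nu_s$ defined by its monomials $b^\alpha[m]$. The inequality holds in $F$. Let $F^0\subset F$ be the closed span of the monomials which map to the $\epsilon_\beta$, so that $F^0\to M$ is an isometric isomorphism. It suffices to show that $F\to M$ does not decrease $\nu_s$.

Let $J=\ker(F\to M)$. Since $M$ is torsion free, $\bar J=\ker(\bar F\to\bar M)$. Since $\mathrm{gr}\,\bar F\to\mathrm{gr}\,\bar M$ is surjective, its kernel is $\mathrm{gr}\,\bar J$. Choose finitely many $\rho_i\in J$ such that the symbols of the $\bar\rho_i$ generate $\mathrm{gr}\,\bar J$. View $\bar F$ inside $F$ by means of $k\subset\OO$. As $\rho_i-\bar\rho_i$ is divisible by $\varpi$, for small $s$ we have $\nu_s(\rho_i-\bar\rho_i)\ge\nu_s(\bar\rho_i)+s$.

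A monomial of degree $d$ is the sum of an element of $\bar F^0$ of degree $\ge d$, of terms $\lambda_i\bar\rho_i$ with $\deg\lambda_i+\deg\bar\rho_i\ge d$, and of an element of degree $>d$. Replace $\bar\rho_i$ by $\rho_i$ in this expression. It follows that each $y\in F$ is congruent modulo $J$ to $y^0+y'$, with $y^0\in F^0$, $\nu_s(y^0)\ge\nu_s(y)$ and $\nu_s(y')\ge\nu_s(y)+s$. We conclude by iterating.
\end{proof}

\begin{corollary}\label{cor:dense}
1. Let $\Pi=M^\vee$ be an admissible Banach representation. Then $\Pi^{\la}=\varinjlim_sM_s^\vee$. This is an admissible locally analytic representation, it is dense in $\Pi$, and $(\Pi^{\la})^\vee=M_{\rig}$.

2. If $M'$ also has a monomial basis, then every $\Lambda$-linear map $M\to M'_{\rig}$ is bounded for $\nu_s$, for each small $s$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:basis}, a functional which is bounded for $\nu_s$ satisfies (\ref{eq:nadic}). For the converse, evaluate on $\epsilon_\beta=b^\alpha m$. The basis dual to $(\epsilon_\beta)$ spans a dense subspace of $\Pi$, and $S$ generates $M_{\rig}$ over the distribution algebra. For 2, apply Lemma \ref{lem:basis} to the images of the $b^\alpha m$.
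\end{proof}

\subsection{Principal series and Jacquet modules}\label{subsec:ps}

Let $\xi$ be the character of $\bar B$ with $\xi(\mathrm{diag}(x,y))=\delta_1\chi^{-1}(x)\delta_2(y)$. Let $\PS^{\cont}(\delta_1,\delta_2)$ be the space of continuous $\phi:G\to L$ with $\phi(g\bar b)=\xi(\bar b)^{-1}\phi(g)$, on which $G$ acts by left translation. Let $\PS(\delta_1,\delta_2)$ be its subspace of locally analytic vectors.

We write $\phi(x)$ for $\phi(u(x))$, and $\phi(\infty)$ for $\phi(w)$. Then $(a(y)\phi)(x)=\delta_1\chi^{-1}(y)\phi(x/y)$ and $(a(y)\phi)(\infty)=\delta_2(y)\phi(\infty)$. Decomposing according to the support gives
$$\PS(\delta_1,\delta_2)=\mc{C}^{\la}(\ZZ_p)\oplus\tau\mc{C}^{\la}(\ZZ_p),\qquad \PS(\delta_1,\delta_2)^\vee=\R^+(\delta_2)\oplus\tau\R^+(\delta_2).$$
In these coordinates, and for fixed $\omega$, the actions of $I$ and $\tau$ do not depend on $\delta_2(p)$. If $\delta_2$ is unitary then, by (\ref{eq:riemann}), the module of measures $\OO[[X]]\oplus\tau\OO[[X]]$ is a $G$-submodule of $\OEE(\delta_2)\boxtimes\PP^1$.

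By (\ref{eq:holder}), a locally analytic $\phi$ with $\phi(\infty)=0$ decreases rapidly:
\begin{equation}\label{eq:rapid}
\val\phi(x)\ge sp^n-Cn\qquad\text{for }|x|=p^n,\ n\ge1.
\end{equation}

\begin{definition}
Put $U=\sum_{i=0}^{p-1}u(i)t$. For a Banach or locally analytic representation $\Pi$, let $J_\delta(\Pi)$ be the space of locally analytic vectors $v$ fixed by $u(\ZZ_p)$ such that $Uv=\delta(p)v$ and $a(y)v=\delta\chi^{-1}(y)v$ for $y\in\ZZ_p^\times$.
\end{definition}

These are the eigenspaces of Emerton's Jacquet module (\cite{Eme06}), except that $U$ is not divided by $p$.

\begin{lemma}\label{lem:jacquetps}
The space $J_\delta(\PS(\delta_1,\delta_2))$ is spanned by $1_{\ZZ_p}$ if $\delta=\delta_1$, and is zero otherwise.
\end{lemma}

\begin{proof}
Let $\phi$ belong to it. As $p=0$ in $L$ we have $(U\phi)(\infty)=0$, so $\phi(\infty)=0$. Also
$$\phi(x)=(\delta_1(p)/\delta(p))^n\sum_{i=0}^{p^n-1}\phi((x-i)/p^n).$$
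For $x\notin\ZZ_p$ this tends to $0$ by (\ref{eq:rapid}). So $\phi$ is a multiple of $1_{\ZZ_p}$, which lies in $J_{\delta_1}$.
\end{proof}

The following adjunction resembles the one for ordinary parts in \cite{Eme10}, but it holds in every slope.

\begin{proposition}\label{prop:adjunction}
For a Banach representation $\Pi$, evaluation at $1_{\ZZ_p}$ is an isomorphism
$$\Hom_G(\PS(\delta_1,\delta_2),\Pi)\cong J_{\delta_1}(\Pi).$$
\end{proposition}

\begin{proof}
The translates of $1_{\ZZ_p}$ span a dense subspace, so the map is injective. Let $v\in J_{\delta_1}(\Pi)$, and put $v_n=\delta_1(p)^{-n}t^nv$. Then $\val(v_n)\ge-Cn$, the vector $v_n$ is fixed by $u(p^n\ZZ_p)$, and $v_n=\sum_{i<p}u(ip^n)v_{n+1}$.

Call a sequence negligible if its $n$-th term has valuation $\ge sp^n-Cn$ for some $s>0$. For $c\in\ZZ_p$, the sequence
$$(\bar u(c)-1)v_n=\delta_1(p)^{-n}t^n(\bar u(p^nc)-1)v$$
is negligible, uniformly in $c$. Let $H_n=\bar B(\ZZ_p)u(p^n\ZZ_p)$, a subgroup of $K$, and put
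$$F_n(\phi)=\sum_{g\in K/H_n}\phi(g)\,gv_n .$$
For $h=\bar b\,u(p^nx)\in H_n$, both $hv_n-\xi(\bar b)v_n$ and $\phi(gh)-\xi(\bar b)^{-1}\phi(g)$ are negligible. So a change of representatives alters $F_n(\phi)$ negligibly. The $u(ip^n)$ represent $H_n/H_{n+1}$, hence $F_{n+1}(\phi)-F_n(\phi)$ is negligible too. All these estimates are uniform on bounded sets of $\phi$. Therefore $F=\lim F_n$ exists, and is continuous and $K$-equivariant.

If $\phi$ is supported in $\ZZ_p$ then $F(\phi)=\lim_n\sum_{i<p^n}\phi(i)u(i)v_n$. This gives $F(1_{\ZZ_p})=v$, and $F(t\phi)=tF(\phi)$ for such $\phi$. If $\phi$ is supported outside $\ZZ_p$, we apply the last equality to $\tau\phi$. Since $t\tau=pw$, we get
$$t\tau F(\phi)=F(t\tau\phi)=tF(\tau\phi)=twF(t\phi),$$
and again $F(t\phi)=tF(\phi)$. So $F$ is $G$-equivariant.
\end{proof}

\subsection{Extensions of principal series}

\begin{proposition}\label{prop:ext}
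Suppose that $\delta_1(p)\neq\delta_2(p)$. Up to isomorphism there is exactly one nonsplit locally analytic extension of $\PS(\delta_2,\delta_1)$ by $\PS(\delta_1,\delta_2)$ with central character $\omega$. It is admissible, and $1_{\ZZ_p}\in\PS(\delta_2,\delta_1)$ has no lift to it which is fixed by $u(1)$.
\end{proposition}

\begin{proof}
Let $P=u(\QQ_p)a(\QQ_p^\times)$ and $\mc{B}=\PS(\delta_2,\delta_1)^*\otimes\delta_2$. Pushing out an extension along $\phi\mapsto\phi(\infty)$ gives an extension of representations of $B$, that is, a class in $H^1(P,\mc{B})$. Conversely, a continuous cocycle $c$ is locally analytic, because $c(g^{p^n})=(g-1)^{p^n-1}c(g)$. So we may apply locally analytic induction from $B$ to the corresponding extension, and pull back along $\PS(\delta_2,\delta_1)\to\mathrm{Ind}_B^G\PS(\delta_2,\delta_1)$. As in Shapiro's lemma, the two constructions are inverse to each other. Extensions of admissible representations are admissible. It remains to compute $H^1(P,\mc{B})$.

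Let $\mc{S}$ be the quotient of $\mc{B}$ by the line of Dirac masses at $\infty$. The group $P$ acts on this line by $\delta_2\delta_1^{-1}$. We have $H^i(\QQ_p,L)=0$ for $i>0$, since the restriction maps between the groups $H^1(p^{-n}\ZZ_p,L)$ vanish. As $\delta_2\delta_1^{-1}(p)\ne1$, the line has no $P$-cohomology. Thus $H^1(P,\mc{B})=H^1(P,\mc{S})$.

Locally constant functions with compact support in $\QQ_p$ are dense among the $\phi$ with $\phi(\infty)=0$. So $\mc{S}$ embeds into the space of finitely additive measures on $\QQ_p$, and we have
$$\mc{S}\subset\mc{M}=\varprojlim_\psi L[[X]]\subset\mc{M}'=\varprojlim_\psi L((X)).$$
On a sequence $(z_n)$, the element $t$ acts by a shift, $a(y)$ acts by $\chi(y)\sigma_y$ for a unit $y$, and $u(b)$ multiplies $z_n$ by $(1+X)^{p^nb}$ for large $n$. The operator $u(1)-1$ is bijective on $\mc{M}'$. So every cocycle with values in $\mc{S}$ has the form $c(g)=(g-1)h$ for a unique $h\in\mc{M}'$.

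Since $c(u(p^{-n}))\in\mc{M}$, each $h_n$ has at most a simple pole. As $\psi(1/X)=1/X$, the residue $\lambda$ of $h_n$ does not depend on $n$. It equals $c(u(1))(1_{\ZZ_p})$, and so depends only on the class of $c$. We claim that $\lambda:H^1(P,\mc{S})\to L$ is bijective. This also gives the last assertion of the proposition.

For $h=(1/X)_n$, the measures $(g-1)h$ have values in $k$. By (\ref{eq:rapid}) they define a continuous cocycle in $\mc{S}$, and it has $\lambda=1$.

Suppose now that $\lambda=0$, so that $h\in\mc{M}$. We must show that $h\in\mc{S}$. From $Xh_0\in\R^+$ we get $h_0\in\R^+$. Subtracting $h_0$, we may assume that $h$ vanishes on $\ZZ_p$. Then $h=\sum_{n\ge0}t^{-n}\mu$ in $\mc{M}$, where $\mu=(1-t^{-1})h\in\mc{S}$ vanishes on $\ZZ_p$. Represent $\mu$ by $\tau f$ with $f\in X\R^+$. Then $t^{-n}\mu=\alpha^n\tau\varphi^n(f)$ for a constant $\alpha$. So the series converges in $\mc{S}$.
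\end{proof}

\section{Microlocalization}\label{sec:micro}

In this section we show how a $G$-stable lattice in $D\boxtimes\PP^1$ produces a $(\varphi,\Gamma)$-module over the Robba ring.

\subsection{An estimate modulo $\varpi$}

\begin{lemma}\label{lem:modp}
Let $D$ be an \'etale $(\varphi,\Gamma)$-module over $k((X))$, and let $\deg$ be the $X$-adic valuation attached to a basis. There is $C$ such that for large $n$, all $g\in K_n$ and all $z\in D$,
$$\deg((g-1)z)\ge\deg(z)+p^n-C.$$
\end{lemma}

\begin{proof}
By the Iwahori factorization we may treat $u(b)$, $a(y)$ and $\bar u(c)$ separately. The first case is clear, and so is the second for $D=k((X))$. In general let $\Phi$ and $\Sigma$ be the matrices of $\varphi$ and $\sigma_y$. Their commutation gives
$$(\Sigma-1)\sigma_y(\Phi)=\Phi\varphi(\Sigma-1)+\Phi-\sigma_y(\Phi).$$
So $\deg(\Sigma-1)\ge\min(p\deg(\Sigma-1),p^n)-C$. Since $\Sigma\to1$ as $y\to1$, this forces $\deg(\Sigma-1)\ge p^n-C$ for large $n$. The lemma follows for upper triangular $g$.

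Let $g=\bar u(c)$, and let $S_m$ be the $m$-th sum in (\ref{eq:riemann}), so that $S_0=z$. For $j<p^{m+1}$, put $z_j=\psi^{m+1}((1+X)^{-j}z)$ and let $i$ be the residue of $j$ modulo $p^m$. Then
$$S_{m+1}-S_m=\sum_jg_iu(j)t^{m+1}(\gamma_j-1)z_j,\qquad \gamma_j=t^{-m-1}u(-j)g_i^{-1}g_ju(j)t^{m+1}.$$
For $g(x)=x/(1+cx)$ we have $g'(j)\equiv g'(i)$ modulo $p^{n+m}$ and $g(j)\equiv g_i(j)$ modulo $p^{n+2m}$. So $\gamma_j$ is upper triangular and lies in $K_{n+m-1}$. Uniformly in $m$ we have $\deg z_j\ge p^{-m-1}\deg z-C$ and $\deg\varphi^{m+1}(y)\ge p^{m+1}(\deg y-C)$. Hence
$$\deg(S_{m+1}-S_m)\ge\deg z+p^{m+1}(p^{n+m-1}-C).$$
For large $n$, the right hand side is smallest at $m=0$.
\end{proof}

\subsection{Overconvergence}\label{subsec:overconv}

Let $D$ be a free \'etale $(\varphi,\Gamma)$-module of rank $d$ over $\OEE$, and put $\bD=D\boxtimes\PP^1$. A \emph{lattice} is a compact $\OO$-submodule $M\subset\bD$ such that $\bD/M$ is torsion free and $\bar M$ is open in $\bar\bD$. For the rest of this section we fix a $G$-stable lattice $M$.

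Choose $m_1,\dots,m_d\in M$ whose reductions lie in $\bar D$ and form a basis of it. The elements $e_i=\Res(m_i)$ form a basis of $D$. This basis defines $\deg$ on $\bar D$ and $\val_s$ on $D$. We extend them to $\bar\bD$ and $\bD$ by taking the minimum over the two components. Choose $n_1,\dots,n_f\in M$ such that the symbols of their reductions form a basis of the part of $\mathrm{gr}\,\bar M$ of negative degree. Let $(\epsilon_\beta)$ be the family
$$X^jm_i,\qquad \tau X^jm_i,\qquad n_1,\dots,n_f\qquad(j\ge0,\ 1\le i\le d).$$

Fix $q$ so large that $q+\deg\bar n_l\ge0$ for all $l$, and that $b_2$ and $b_3$ raise degrees on $\bar D$ by at least $q+1$. This is possible by Lemma \ref{lem:modp}, because $h_2$ and $h_3$ are congruent to $1$ modulo $pq$. On $\bar D$ the element $b_1$ raises degrees by exactly $q$. On $\tau\bar D$ the roles of $b_1$ and $b_2$ are exchanged. Therefore $(\epsilon_\beta)$ is a monomial basis, with $S$ consisting of the $n_l$ and of the elements with $j<q$. In particular, \emph{the Banach representation $M^\vee$ is admissible}.

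Put $M^+=\bigoplus_i\OO[[X]]m_i$. Write $X^qx=A_0x+A_1x$, with $A_0x\in M^+$ and $A_1x\in\tau M^+\oplus\bigoplus_l\OO n_l$. By induction,
\begin{equation}\label{eq:iterate}
X^{ql}x=\sum_{j<l}X^{q(l-1-j)}A_0A_1^jx+A_1^lx.
\end{equation}

\begin{lemma}\label{lem:gain}
For small $s$ and all $x\in M$,
$$\nu_s(A_0x)\ge\nu_s(x)+qs,\qquad\nu_s(A_1x)\ge\nu_s(x)+(q+1)s.$$
If $x\in\tau M^+$ then also $\nu_s(A_0x)\ge\nu_s(x)+(q+1)s$.
\end{lemma}

\begin{proof}
The first inequality follows from Lemma \ref{lem:basis}. We check the others on the $\epsilon_\beta$, noting that $A_1$ kills $M^+$. For a fixed $y\in M$ with $\deg\bar y\ge j$, we have $\nu_s(y)\ge js$ for small $s$. Since $b_1$ raises degrees on $\tau\bar D$ by at least $q+1$, this settles the finitely many cases $x=n_l$ and $x=\tau X^jm_i$ with $j<q$. The remaining basis vectors are the $b_2^l\tau X^jm_i$. For these, use Lemma \ref{lem:basis} and $b_1b_2^l-b_2^lb_1\in\nn^{l+2}$.
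\end{proof}

\begin{proposition}\label{prop:overconv}
1. The module $D^\dagger=\bigoplus_i\OEE^\dagger e_i$ is an \'etale $(\varphi,\Gamma)$-module, and it contains $\Res(M)$.

\noindent Put $\Delta=\R\otimes D^\dagger$, $\Delta^{(0,r]}=\bigoplus_i\R^{(0,r]}e_i$ and $\bDelta^{(0,r]}=\Delta^{(0,r]}\oplus\tau\Delta^{(0,r]}$. For small $r$ the following hold.

2. The inclusion $M\subset\bD$ extends to a map $M_{\rig}\to\bDelta^{(0,r]}$, under which $\nu_s=\val_s$ for $s\le r$. There is a topological decomposition $\bDelta^{(0,r]}=M_{\rig}\oplus Q_r$ in which $Q_r$ is a Banach space.

3. For $x\in M_{\rig}$ and $s\le r$, we have $\val_s(\Res x)=\lim_{N\to\infty}(\nu_s(X^Nx)-Ns)$.

4. The space $Q_r$ injects continuously into the unitary Banach representation $Q=(\bD/M)[1/\varpi]$. The resulting maps $\theta:\bDelta^{(0,r]}\to Q$ are compatible as $r$ varies, and $\theta(\varphi z)=t\theta(z)$ for $z\in\Delta$.
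\end{proposition}

\begin{proof}
1. Identify $M^+$ with $\bigoplus_i\OO[[X]]e_i$ by means of $\Res$. We claim that
\begin{equation}\label{eq:series}
\Res(x)=\sum_{l\ge0}X^{-q(l+1)}A_0A_1^lx\qquad(x\in M).
\end{equation}
By (\ref{eq:iterate}), we must show that $X^{-ql}\Res(A_1^lx)\to0$ in $D/\varpi^a$, for each $a$. By Lemma \ref{lem:gain}, modulo $\varpi^a$ the element $A_1^lx$ involves only the $\epsilon_\beta$ with $d_\beta\ge(q+1)l-C_a$. So it suffices to see that $\Res(\epsilon_\beta)$ has $X$-adic valuation at least $d_\beta-C_a$ in $D/\varpi^a$. This is clear except for $\tau X^jm_i=Y^j\tau m_i$, where $Y=\bar u(p)-1$. Apply Lemma \ref{lem:modp} to $D/\varpi^a$, viewed as a module over $k((X))$. It shows that $Y^{p^n}=\bar u(p^{n+1})-1$ raises valuations by at least $p^n$ for some $n$. The claim follows.

The $l$-th term of (\ref{eq:series}) has $\val_s\ge\nu_s(x)+ls$. Hence $\Res(M)\subset D^\dagger$ and $\val_s(\Res x)\ge\nu_s(x)$. For $x\in\tau M^+$ we even get $\val_s(\Res x)\ge\nu_s(x)+s$.

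Now $\Res(M)$ is stable under $X$, $\Gamma$ and $\psi$. So the matrices of the $\sigma_y$ are overconvergent and depend continuously on $y$. By (\ref{eq:psi}) the inverse of the matrix of $\varphi$ is overconvergent. Its determinant is a unit of $\OEE$, hence of $\OEE^\dagger$.

2. View the symbol of $\bar\epsilon_\beta$ as a $k$-linear combination of the monomials $X^{d_\beta}e_i$ and $\tau X^{d_\beta}e_i$. For small $s$, it differs from $\epsilon_\beta$ by an element with $\val_s\ge(d_\beta+1)s$. For $X^jm_i$ and $\tau X^jm_i$, this is the estimate on $\tau M^+$ which we just obtained. For the $n_l$, it holds because an element of $\varpi\OEE^\dagger$ has $\liminf_{s\to0}\val_s\ge1$.

Complete the symbols to a basis of $\mathrm{gr}\,\bar\bD$ by adding monomials $\eta_\gamma$ of negative degree. By successive approximation, $(\epsilon_\beta,\eta_\gamma)$ is an orthogonal basis for each $\val_s$ with $s\le r$, and the expansion of an element of $\bDelta^{(0,r]}$ does not depend on $s$. Let $Q_r$ be the closed span of the $\eta_\gamma$. It is a Banach space because $\val_s\ge\val_r$ on it.

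3. The last term of (\ref{eq:iterate}) is orthogonal to the others, and $\nu_s(A_1^lx)-qls\to\infty$. With (\ref{eq:series}) this gives the limit along multiples of $q$. Apply it to $X^jx$ for each $j<q$.

4. The $\eta_\gamma$ form an orthonormal basis of $Q$, which gives the injection. The successive approximation in part 2 preserves integrality. So $\theta$ agrees with the projection $\bD\to\bD/M$ on elements with coefficients in $\OO$. For these the formula holds because $t=\varphi$ on $D$, and they span a dense subspace.
\end{proof}

\subsection{Properties of the restriction map}

We now study $\Res:M_{\rig}\to\Delta$. By continuity it commutes with $X$ and $\Gamma$, and it takes $t^{-1}$ to $\psi$. It is universal for these properties, in the following sense.

\begin{proposition}\label{prop:universal}
Let $\Delta'$ be a $(\varphi,\Gamma)$-module over $\R$. Let $f:M_{\rig}\to\Delta'^{(0,r]}$ be a linear map which is bounded from $\nu_s$ to $\val_s$ for each small $s$, commutes with $X$ and $\Gamma$, and takes $t^{-1}$ to $\psi$. Then $f=\tilde f\circ\Res$ for a unique morphism of $(\varphi,\Gamma)$-modules $\tilde f:\Delta\to\Delta'$.
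\end{proposition}

\begin{proof}
Define an $\R$-linear map by $\tilde f(e_i)=f(m_i)$. Apply $f$ to (\ref{eq:iterate}) and divide by $X^{ql}$. By Lemma \ref{lem:gain} the last term tends to $0$ for $\val_s$. So (\ref{eq:series}) gives $f=\tilde f\circ\Res$. On the spanning set $\Res(M)$, the map $\tilde f$ commutes with $\Gamma$ and $\psi$. By (\ref{eq:psi}) it agrees there with $\varphi^*\tilde f$. Hence it commutes with $\Gamma$ and $\varphi$.
\end{proof}

\begin{proposition}\label{prop:fullrank}
Let $M'\subset M_{\rig}$ be a subspace stable under $I$ and $\tau$. Suppose that $\Res(M')$ contains $d$ elements which are linearly independent over $\R$. Then the annihilator $M'^\perp\subset M_{\rig}^*$ is finite dimensional.
\end{proposition}

\begin{proof}
Let $s$ be small and rational. The quotient of $\bigoplus_i\R_se_i$ by the span of $\Res(M')$ is supported on a finite $\Gamma$-stable subset of the circle $\val(X)=s$. A point $x$ with a finite orbit satisfies $(1+x)^{p^n}=1$ for some $n$, which in characteristic $p$ means that $x=0$. So the quotient vanishes.

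Write $e_i$ as an $\R_s$-linear combination of elements of $\Res(M')$, and approximate the coefficients by Laurent polynomials. We get an integer $N$ and elements $x_i\in M'$ with $\val_s(\Res(x_i-X^Nm_i))>Ns+1$. By Proposition \ref{prop:overconv}.3, for large $l$,
$$\nu_s(X^lx_i-X^{l+N}m_i)\ge(l+N)s+1.$$
By Proposition \ref{prop:overconv}.2 the operator $\tau$ preserves $\nu_s$. Hence for all but finitely many $\beta$ there is $x_\beta\in M'$ with $\nu_s(x_\beta-\epsilon_\beta)\ge\nu_s(\epsilon_\beta)+1$. An element of $M'^\perp\cap M_s^*$ which kills the remaining $\epsilon_\beta$ must vanish, as one sees by computing its norm. So $M'^\perp\cap M_s^*$ is finite dimensional.

This space is stable under $G_0$. By Lemma \ref{lem:findim} it is fixed by $u(p^n)$ and $\bar u(p^{n+1})$ for some $n$. Its elements therefore kill $X^jm_i$ and $\tau X^jm_i$ for $j\ge p^n$, and so are bounded for every $\nu_{s'}$. Thus the space does not depend on $s$, and it equals $M'^\perp$.
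\end{proof}

\begin{corollary}\label{cor:psirred}
Every proper closed subrepresentation of $\PS(\delta_1,\delta_2)$ or of $\PS^{\cont}(\delta_1,\delta_2)$ is finite dimensional. If $\delta_1\neq\delta_2\chi$, both representations are irreducible.
\end{corollary}

\begin{proof}
The actions of $I$ and $\tau$ are those on a unitary principal series. So we may apply Proposition \ref{prop:fullrank} to the lattice of measures, for which $d=1$. The continuous case follows by the density of locally analytic vectors in a subrepresentation. By Lemma \ref{lem:findim}, a nonzero finite dimensional subrepresentation exists only if $\xi$ factors through the determinant.
\end{proof}

\begin{lemma}\label{lem:support}
The kernel of $\Res:M_{\rig}\to\Delta$ is stable under $I$.
\end{lemma}

\begin{proof}
It is stable under $B(\ZZ_p)$. For $h\in G_0$ and $N=qp^j$, the commutator of $h$ and $h_1^{p^j}$ lies in $G_0^{p^{j+1}}$. So $X^Nh-hX^N$ lies in $\nn^{p^{j+1}}$, and raises $\nu_s$ by at least $pNs$. By Proposition \ref{prop:overconv}.3, the kernel is stable under $G_0$.

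Let $g\in I$ and $\Res(x)=0$. For $i\in\ZZ_p$ put $j=g^{-1}(i)$. Then $t^{-n}u(-i)g=g't^{-n}u(-j)$, where $g'\in\bar B(\ZZ_p)$ has its lower left entry divisible by $p^n$. If $p^n\ge pq$, then $g'$ preserves the kernel. Also $t^{-n}u(-j)x$ lies in the kernel. So $\psi^n((1+X)^{-i}\Res(gx))=0$ for all $i$, and $\Res(gx)=0$ by (\ref{eq:psi}).
\end{proof}

\section{The local correspondence}\label{sec:local}

In this section we prove Theorems \ref{intro:banach} and \ref{intro:la}.

\subsection{Construction of $\Pi(V)$}

Let $V$ be a two-dimensional representation of $\Gal_{\QQ_p}$ over $L$ with determinant $\omega\chi$. Choose a stable $\OO$-lattice $V_0\subset V$, and put $D=D(V_0)$ and $\bD=D\boxtimes\PP^1$.

\begin{proposition}\label{prop:sharp}
The set $M^\sharp$ of elements of $\bD$ with a relatively compact $G$-orbit is a $G$-stable lattice.
\end{proposition}

\begin{proof}
We first show that $\bD/\varpi^a$ has a $G$-stable compact open subgroup. Let $A$ be the framed deformation ring of $\bar V_0$ over $W(k)$ with determinant $\zeta\varepsilon$. It is reduced and flat over $\ZZ_p$ (\cite{BIP23}). So the primes $\mathfrak p$ with $A/\mathfrak p$ finite flat over $\ZZ_p$ have intersection zero. By compactness, the kernel of $A\to\OO/\varpi^a$ contains the intersection of finitely many of them. Hence $V_0/\varpi^a$ is a subquotient of a finite sum of representations as in Theorem \ref{thm:colmez}.2. The property we want passes to finite sums and subquotients.

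Let $M_a\subset\bD/\varpi^a$ be the set of elements with a relatively compact orbit. It is an open $G$-stable $\OO$-submodule. On $D/\varpi^a$ we have $\deg\psi(y)\ge\deg(y)/p-C_a$. So the equalities $\Res(z)=\psi^n\Res(t^nz)$ show that $\Res(M_a)$ is bounded, and $M_a$ is compact.

Thus $M^\sharp=\varprojlim M_a$ is compact. It is saturated because multiplication by $\varpi$ is a closed embedding of $\bD$. By compactness, its image in $\bar\bD$ is the intersection of the images of the $M_a$. Each of these images is open and $G$-stable, so it contains every $z\in\bar D$ with $\varphi^n(z)\to0$. Such $z$ form a neighborhood of $0$ in $\bar D$. As the intersection is stable under $\tau$, it is open.
\end{proof}

By \S\ref{subsec:overconv} the unitary representation $(M^\sharp)^\vee$ is admissible, so its $\SL_2(\QQ_p)$-invariants are finite dimensional. Their annihilator $M\subset M^\sharp$ is again a $G$-stable lattice.

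\begin{definition}
We put $\Pi(V)=M^\vee$, and we let $\Delta(V)$ be the module attached to $M$ by Proposition \ref{prop:overconv}.
\end{definition}

Neither object depends on $V_0$. Both constructions commute with twists by $k$-valued characters, so they extend by twisting to all determinants. By Lemma \ref{lem:findim}, the representation $\Pi(V)$ has no nonzero finite dimensional subrepresentation. By Lemma \ref{lem:robba}.1, the module $\Delta(V)$ is the usual $D_{\rig}(V)$. By slope theory, $\Delta(V)$ determines $V$, and every \'etale module of rank two has this form.

\subsection{Jacquet modules}

Put $\Pi=\Pi(V)$ and $\Delta=\Delta(V)$.

\begin{theorem}\label{thm:jacquet}
There are natural isomorphisms
$$J_{\delta_1}(\Pi)\cong\Hom_{\varphi,\Gamma}(\Delta,\R(\delta_2))\cong\Hom_{\varphi,\Gamma}(\R(\delta_1),\Delta).$$
If $\tilde f:\Delta\to\R(\delta_2)$ corresponds to $F:\PS(\delta_1,\delta_2)\to\Pi$, then the transpose $F^\vee:M_{\rig}\to\R^+(\delta_2)\oplus\tau\R^+(\delta_2)$ is the restriction of $\tilde f\oplus\tilde f$.
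\end{theorem}

\begin{proof}
The second isomorphism comes from $\det\Delta=\R(\delta_1\delta_2)$. Let $v\in J_{\delta_1}(\Pi)$, and let $F$ be given by Proposition \ref{prop:adjunction}. By Corollary \ref{cor:dense}.2, the first component $f$ of $F^\vee$ satisfies the hypotheses of Proposition \ref{prop:universal}. This gives $\tilde f$, and $v$ is the functional $x\mapsto f(x)|_{X=0}$.

Conversely, let $\tilde f$ be given and put $f=\tilde f\circ\Res$. As $M$ is compact, the functions $\phi_{f(x)}$ with $x\in M$ satisfy (\ref{eq:holder}) uniformly. From $f(x)=\psi^nf(t^nx)$ we get
$$\phi_{f(x)}(y)=\delta_2(p)^{-n}\phi_{f(t^nx)}(p^ny).$$
Letting $n\to\infty$, we see that $\phi_{f(x)}$ is constant. That is, $f(M)\subset X^{-1}\R^+(\delta_2)$.

The residue of $f$ is then a vector $v'\in\Pi$ which is an eigenvector for $t$. In a unitary representation, such a vector is fixed by $\SL_2(\QQ_p)$. Indeed, $(\bar u(c)-1)v'$ has the same valuation as $(\bar u(p^nc)-1)v'$ for all $n$, and similarly for $u(b)$. So $v'=0$ and $f(M)\subset\R^+(\delta_2)$.

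The functional $v(x)=f(x)|_{X=0}$ is bounded for $\nu_s$, so it is a locally analytic vector of $\Pi$. It is fixed by $u(\ZZ_p)$, and for a unit $y$ the element $a(y)$ acts on it by $\omega\delta_2^{-1}(y)=\delta_1\chi^{-1}(y)$. By (\ref{eq:psi}) we have $Uv=\omega\delta_2^{-1}(p)v=\delta_1(p)v$. So $v\in J_{\delta_1}(\Pi)$. Finally $v$ determines $f$, since the mass of $i+p^n\ZZ_p$ under the distribution $f(x)$ is $\delta_2(p)^nv(t^{-n}u(-i)x)$. Hence the two constructions are inverse to each other.
\end{proof}

\subsection{Subrepresentations}

\begin{proposition}\label{prop:irred}
1. The representation $\Pi^{\la}$ is irreducible if and only if $\Delta$ is not trianguline.

2. If $V$ is irreducible, then $\Pi$ is irreducible and is not ordinary.
\end{proposition}

\begin{proof}
1. Let $M'\subset M_{\rig}$ be a nonzero closed $G$-stable subspace. Then $\Res(M')\neq0$ by Proposition \ref{prop:overconv}.2. Let $W$ be its span over the fraction field of $\R$. By (\ref{eq:psi}) we have $W\subset\varphi^*W$, so the two spaces are equal. Thus $W\cap\Delta$ is a nonzero sub-$(\varphi,\Gamma)$-module. If $\Delta$ is not trianguline it has rank two. Then $M'^\perp$ is finite dimensional by Proposition \ref{prop:fullrank}, and hence zero.

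Suppose instead that there is an exact sequence
\begin{equation}\label{eq:tri}
0\to\R(\delta_1)\to\Delta\xrightarrow{\tilde f}\R(\delta_2)\to0,
\end{equation}
and let $\be$ be the standard basis of $\R(\delta_1)$. We have $t^n\theta(X\be)=\delta_1(p)^n\theta(X^{p^n}\be)\to0$. Since $t$ is an isometry of $Q$, we get $\theta(X\be)=0$, that is, $X\be\in M_{\rig}$. So the nonzero $G$-equivariant map $F^\vee$ of Theorem \ref{thm:jacquet} has a nonzero kernel, and $\Pi^{\la}$ is reducible.

2. Let $\Pi_1$ be a proper closed subrepresentation, with annihilator $M_1\subset M$. As in part 1, $\Res(M_1)$ spans a nonzero sub-$(\varphi,\Gamma)$-module of $D[1/\varpi]$, and this must be everything. Proposition \ref{prop:fullrank} applied to $M_1[1/\varpi]$ shows that $\Pi_1^{\la}=0$. So $\Pi_1=0$ by Corollary \ref{cor:dense}.

If $\Pi$ were ordinary, then by Corollary \ref{cor:psirred} it would be a quotient of a unitary $\PS^{\cont}(\delta_1,\delta_2)$. Theorem \ref{thm:jacquet} would give a nonzero map from $\Delta$ to the \'etale module $\R(\delta_2)$, and $V$ would be reducible.
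\end{proof}

\begin{theorem}\label{thm:trianguline}
Suppose that $\Delta=\Delta(V)$ sits in an exact sequence (\ref{eq:tri}) with $\val\delta_1(p)\neq0$. Then there is a nonsplit exact sequence
$$0\to\PS(\delta_1,\delta_2)\to\Pi^{\la}\to\PS(\delta_2,\delta_1)\to0.$$
\end{theorem}

\begin{proof}
Take $r$ so small that (\ref{eq:tri}) is defined and exact over $\R^{(0,r]}$. Let $F^\vee:M_{\rig}\to\PS(\delta_1,\delta_2)^\vee$ be as in Theorem \ref{thm:jacquet}. Its kernel is
$$M'=M_{\rig}\cap(\R^{(0,r]}\be\oplus\tau\R^{(0,r]}\be).$$

\emph{Step 1: $F^\vee$ is surjective.} Choose a continuous linear map $\sigma:\PS(\delta_1,\delta_2)^\vee\to\bDelta^{(0,r]}$ with $(\tilde f\oplus\tilde f)\sigma=1$. Let $\sigma_1$ and $\sigma_2$ be its components in $M_{\rig}$ and $Q_r$. Define $c:Q_r\to\PS(\delta_1,\delta_2)^\vee$ by applying $\tilde f\oplus\tilde f$ and dropping the polar parts. Then $F^\vee\sigma_1=1-c\sigma_2$.

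The endomorphism $\sigma_2c$ of the Banach space $Q_r$ is compact, since bounded subsets of $\R^+$ are relatively compact. So $1-\sigma_2c$ has finite dimensional cokernel (\cite{Ser62}), and hence so does $1-c\sigma_2$. The image of $F^\vee$ therefore has finite codimension, and is closed. By Corollary \ref{cor:psirred} it is everything.

\emph{Step 2: $M'$ contains $\PS(\delta_2,\delta_1)^\vee$.} We have $t\theta(\be)=\delta_1(p)\theta(\be)$. As $t$ is an isometry, $\theta(\be)=0$, so $\be\in M'$.

Say that $x\in M_{\rig}$ vanishes on the ball $g\ZZ_p\subset\PP^1$ if $\Res(g^{-1}x)=0$. The stabilizer of $\ZZ_p$ in $G$ is $\QQ_p^\times I$, so this is well defined by Lemma \ref{lem:support}. By (\ref{eq:psi}), $x$ vanishes on a ball if and only if it vanishes on its $p$ maximal proper sub-balls. It follows that an element of $M'$ vanishes on all balls not containing $0$ if and only if it lies in $\bigcap_n\varphi^n(\R)\be=L\be$.

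Hence the line $L\be$ is stable under the stabilizer $\bar B$ of $0$. Applying $\Res$, we see that $a(y)$ acts on it by $\delta_1(y)$. So $\bar B$ acts on $\be$ as it does on the Dirac mass at $0$ in $\PS(\delta_2,\delta_1)^\vee$. By Lemma \ref{lem:support} we have $u(b)\be=(1+X)^b\be$ for $b\in\ZZ_p$. These elements span a dense subspace of $\R^+\be$, so $M'$ contains $M''=\R^+\be\oplus\tau\R^+\be$. The obvious isomorphism $\PS(\delta_2,\delta_1)^\vee\cong M''$ is $G$-equivariant on Dirac masses, and hence everywhere.

\emph{Step 3: $M'=M''$.} The polar parts form a Banach space complementary to $M''$ in $\R^{(0,r]}\be\oplus\tau\R^{(0,r]}\be$. Its intersection with $M'$ is a Banach space which is closed in $M_{\rig}$. So it has a compact unit ball, and $M'/M''$ is finite dimensional.

By Lemma \ref{lem:findim}, the operator $X$ kills $M'/M''$, and $t^2\in p\,\SL_2(\QQ_p)$ acts on it by the unit $\omega(p)$. The image of $\Res:M'/M''\to\R\be/\R^+\be$ thus lies in the line spanned by $X^{-1}\be$. On this line $\psi$ acts by $\delta_1(p)^{-1}$, which is not a unit of $\OO$. So the image is zero. Since $M'$ is stable under $\tau$, we get $M'=M''$.

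Dualizing gives the exact sequence. The eigenvalues of $U$ on the unitary representation $\Pi$ lie in $\OO$. So $\val\delta_1(p)>0>\val\delta_2(p)$, and $J_{\delta_2}(\Pi)=0$. Hence the sequence does not split.
\end{proof}

\subsection{The locally analytic correspondence}

\begin{definition}
Let $\Delta$ have rank two. If $\Delta$ is the twist of $\Delta(V)$ by $\eta$, we put $\Pi(\Delta)=\Pi(V)^{\la}\otimes(\eta\circ\det)$. Otherwise $\Delta$ is an extension of $\R(\delta_2)$ by $\R(\delta_1)$ with $\val\delta_1(p)<\val\delta_2(p)$. If it is split we put $\Pi(\Delta)=\PS(\delta_1,\delta_2)\oplus\PS(\delta_2,\delta_1)$. If it is not, we let $\Pi(\Delta)$ be the extension of Proposition \ref{prop:ext}.
\end{definition}

\begin{theorem}\label{thm:la}
The representation $\Pi(\Delta)$ is admissible, and properties 1--5 of Theorem \ref{intro:la} hold.
\end{theorem}

\begin{proof}
Admissibility and part 2 follow from Corollary \ref{cor:dense} and Proposition \ref{prop:ext}. In the \'etale case, parts 3 and 4 are Theorem \ref{thm:jacquet} and Proposition \ref{prop:irred}. Part 5 follows from Theorem \ref{thm:trianguline}, Proposition \ref{prop:ext} and Corollary \ref{cor:psirred}.

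In the unstable case, parts 4 and 5 follow from the definition and Corollary \ref{cor:psirred}. For part 3 we use Lemma \ref{lem:jacquetps} and the last assertion of Proposition \ref{prop:ext} on one side, and Lemma \ref{lem:robba}.2 on the other. Both sides are lines if $\delta=\delta_1$, or if $\Delta$ is split and $\delta=\delta_2$. Both vanish otherwise.

For part 1, suppose that $\Pi(\Delta)\cong\Pi(\Delta')$. The central characters show that $\det\Delta=\det\Delta'$. By part 3, the two modules contain the same $\R(\delta)$. So if one of them is unstable then both are, they have the same parameters, and both or neither are split. Then $\Delta\cong\Delta'$ by Lemma \ref{lem:robba}.3. Otherwise both are \'etale after a common twist, and we have a $G$-equivariant isomorphism $M_{\rig}\cong M'_{\rig}$ between the completions of their lattices. By Corollary \ref{cor:dense}.2 and Proposition \ref{prop:universal}, this isomorphism and its inverse induce mutually inverse maps between $\Delta$ and $\Delta'$.
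\end{proof}

\subsection{The Banach correspondence}

\begin{proposition}\label{prop:identify}
Let $\Pi=N^\vee$ be an irreducible admissible unitary Banach representation of infinite dimension. Suppose that $N$ lies in a block, that $N/\varpi$ has finite length, and that $R^{\ps}$ acts through the pseudocharacter of a two-dimensional representation $V$ over $L$. If $V$ is irreducible then $\Pi\cong\Pi(V)$. Otherwise $\Pi$ is a quotient of a unitary $\PS^{\cont}(\delta_1,\delta_2)$.
\end{proposition}

\begin{proof}
The $\OO$-module $W=\check{\mathbf V}(N)$ is finite free and nonzero. By Theorem \ref{thm:pt}, the Galois action on it satisfies the Cayley--Hamilton identity of $V$. So an irreducible quotient $V'$ of $W[1/\varpi]$ is a constituent of $V$ (\cite[\S2]{Che14}). Let $D'$ be the $(\varphi,\Gamma)$-module of the image of $W$ in $V'$. Passing to the limit in (\ref{eq:montreal}), we get a nonzero $G$-equivariant map $N\to D'\boxtimes\PP^1$. Its image is compact.

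If $V'=V$, the image lies in $M^\sharp$. We get a nonzero map $(M^\sharp)^\vee\to\Pi$, which factors through $\Pi(V)$. It is an isomorphism, since $\Pi(V)$ and $\Pi$ are irreducible and admissible.

Otherwise $D'=\OEE(\delta_2)$ for some $\delta_2$. The image of $N$ in $D'$ is compact and $\psi$ is surjective on it, so it lies in $X^{-1}\OO[[X]]$. As in the proof of Theorem \ref{thm:jacquet}, the residue is a vector of $\Pi$ fixed by $\SL_2(\QQ_p)$, and so it vanishes. Thus $N$ maps to the module of measures. Dualizing gives a nonzero, hence surjective, map $\PS^{\cont}(\delta_1,\delta_2)\to\Pi$.
\end{proof}

\begin{theorem}\label{thm:banach}
Every irreducible admissible unitary Banach representation $\Pi$ has a reduction of finite length. If it is not ordinary, then $\Pi\cong\Pi(V)$ for a unique irreducible $V$. Conversely, $\Pi(V)$ is irreducible and not ordinary for every irreducible $V$.
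\end{theorem}

\begin{proof}
The converse is Proposition \ref{prop:irred}.2. Uniqueness follows from parts 1 and 2 of Theorem \ref{intro:la}.

Write $\Pi=N^\vee$. By irreducibility $N$ lies in one block. The reduction of $\Pi$ is admissible, so its socle has finite length. By Theorem \ref{thm:pt} and Nakayama's lemma, $\mathsf{m}(N)$ is therefore finite over the image $A$ of $R^{\ps}[[\varpi]]$ in $\mathrm{End}(N)$. The ring $A$ is a nonzero $\OO$-flat quotient of a power series ring over $\OO$. After enlarging $L$, there is an $\OO$-algebra map $x:A\to\OO$. By Lemma \ref{lem:specialize}, $N_x^\vee$ is a nonzero closed subrepresentation of $\Pi$, so it equals $\Pi$. If $\Pi$ is finite dimensional it is a character, which is ordinary. Otherwise Proposition \ref{prop:identify} applies.
\end{proof}

\section{The boundary of the eigencurve}\label{sec:global}

In this section $p$ is odd, and $\rho:\Gal_\QQ\to\GL_2(L)$ is irreducible and unramified almost everywhere.

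\subsection{Completed and overconvergent cohomology}

Let $\mc{N}\ge3$ be prime to $p$, such that $\rho$ is unramified outside $\mc{N}p$. Let $Y(K_p)$ be the adelic modular curve with principal tame level $\mc{N}$ and level $K_p$ at $p$. Put
$$\widetilde H_i=\varprojlim_{K_p}H_i(Y(K_p),W(k)).$$
Let $\mc{H}$ be the abstract Hecke algebra generated by $T_\ell$ and $S_\ell^{\pm1}$ for $\ell\nmid \mc{N}p$, and let $\TT$ be the closure of its image in $\mathrm{End}(\widetilde H_1)$. The ring $\TT$ carries a two-dimensional pseudocharacter of $\Gal_\QQ$. Conventions for it differ by a dual and a cyclotomic twist. We choose the one for which the following theorem holds as stated.

\begin{theorem}[{\cite[\S6.3]{Pan22}, \cite{PT21}}]\label{thm:pan}
Let $N$ be obtained from $\widetilde H_1$ by localizing at a maximal ideal of $\TT$ and passing to the largest quotient with a given central character of finite order. Then $N$ lies in one block, up to the twist in the definition of $\mathfrak{C}$. The action of $R^{\ps}$ on it from Theorem \ref{thm:pt} agrees with the action defined by the restriction to $\Gal_{\QQ_p}$ of the pseudocharacter over $\TT$.
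\end{theorem}

The representation $\rho$ defines an eigensystem $x:\mc{H}\to\OO$. We say that $\rho$ is \emph{pro-modular} if $x$ extends to $\TT$ for some $\mc{N}$. Put
$$\Pi_x=\Hom_{W(k)}(\widetilde H_1,L)[x].$$
This is an admissible unitary Banach representation with central character $\chi^{-1}\det\rho_p$. If it is nonzero then $\rho$ is pro-modular.

Suppose that $\delta_1\delta_2=\det\rho_p$. Let $\mc{A}=\mc{C}^{\la}(\ZZ_p)$, with the action of $I$ which it has inside $\PS(\delta_1,\delta_2)$. The overconvergent cohomology $H^1(Y(I),\mc{A}^*)$ has an action of $\mc{H}$, and an operator $U_p$ defined by the maps $\phi\mapsto\phi(i+p\,\cdot)$. We say that $\rho$ has \emph{finite slope, with parameter} $(\delta_1,\delta_2)$, if for some $\mc{N}$ this space contains a nonzero $x$-eigenvector with $U_p$-eigenvalue $\delta_1(p)$.

\begin{remark}\label{rem:eigencurve}
After a twist we may assume that $\delta_2$ is trivial on $\ZZ_p^\times$, so that the weight is a character of $\ZZ_p^\times$. If this character has infinite order, it is a boundary point of weight space. The finite slope eigensystems are then, by construction, the points above it on the extended eigencurve of \cite{JN19}, which is the one used in \cite{Bel24b}. If it has finite order, then for $T\in\mc{H}$ the Fredholm series of $U_pT$ is entire with coefficients in $k$, hence a polynomial. In that case $x$ is $k$-valued, and the twist of $\rho$ has finite image.
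\end{remark}

\begin{lemma}\label{lem:compare}
There is an isomorphism $H^1(Y(I),\mc{A}^*)[x]^{U_p=\delta_1(p)}\cong J_{\delta_1}(\Pi_x)$.
\end{lemma}

\begin{proof}
A finite cell structure on $Y(I)$, taken up to homotopy, gives a complex of finite free $W(k)[[I]]$-modules with homology $\widetilde H_*$. Hence there is a Hecke equivariant spectral sequence
$$\Ext^i_{W(k)[[I]]}(\widetilde H_j,\mc{A}^*)\Longrightarrow H^{i+j}(Y(I),\mc{A}^*).$$
The elements $E_\ell=T_\ell^2-(1+\ell)^2S_\ell$ kill $\widetilde H_0$. So they kill the kernel and the cokernel of the edge map $H^1(Y(I),\mc{A}^*)\to\Hom_I(\widetilde H_1,\mc{A}^*)$.

We claim that $x(E_\ell)\ne0$ for some $\ell$. If not, then by the Chebotarev theorem the projective image of $\Gal_{\QQ(\zeta_p)}$ is unipotent. Then either it fixes a unique line, or the projective image of $\rho$ is cyclic. Both contradict irreducibility. The edge map therefore induces an isomorphism
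$$H^1(Y(I),\mc{A}^*)[x]\cong\Hom_I(\widetilde H_1,\mc{A}^*)[x]=\Hom_I(\mc{A},\Pi_x).$$
On the right, $(U_pF)(\phi)=\sum_{i<p}u(i)tF(\phi(i+p\,\cdot))$. If $U_pF=\delta_1(p)F$, then $F(1)\in J_{\delta_1}(\Pi_x)$. This vector determines $F$, because $F(1_{i+p^n\ZZ_p})=\delta_1(p)^{-n}u(i)t^nF(1)$. By Proposition \ref{prop:adjunction}, every vector of $J_{\delta_1}(\Pi_x)$ occurs.
\end{proof}

\subsection{Modularity of trianguline representations}

\begin{theorem}\label{thm:global}
The representation $\rho$ has finite slope if and only if it is pro-modular and $\Delta(\rho_p)$ is trianguline. In that case, if $\rho_p$ is irreducible, then $\Delta(\rho_p)$ has a unique triangulation, and its parameter is the unique parameter of $\rho$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:compare}, finite slope implies pro-modular. So we assume that $x$ extends to $\TT$, and we study $J_\delta(\Pi_x)$.

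Let $Z$ be the Sylow pro-$p$ subgroup of the group through which the adelic center acts on the tower. It acts on the set of connected components through squaring. As $p$ is odd, this action is free. Hence $\widetilde H_1=\widetilde H_1^0[[Z]]$ and $\TT=\TT^0[[Z]]$, where $\widetilde H_1^0$ is the module of $Z$-coinvariants and $\TT^0$ acts faithfully on it. Changing the restriction of $x$ to $Z$ twists both $\rho$ and $\Pi_x$. We may therefore assume that $x$ is trivial on $Z$.

Then $x$ factors through a local factor $A$ of $\TT^0$. The corresponding summand $N$ of $\widetilde H_1^0$ has a central character of order prime to $p$, so Theorem \ref{thm:pan} applies to it. Since $N$ is dual to an admissible representation, $\mathsf{m}(N)$ is finite over $R^{\ps}$, and hence over $A$. Lemma \ref{lem:specialize} shows that $\Pi_x\ne0$ and that its reduction has finite length. So $\Pi_x$ has finite length. The ring $R^{\ps}$ acts on it through the pseudocharacter of $\rho_p$, and Proposition \ref{prop:identify} applies to its constituents of infinite dimension.

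Let $\Pi\subset\Pi_x$ be an irreducible closed subrepresentation. We claim that it has infinite dimension. If not, it is fixed by $\SL_2(\QQ_p)$. So it lies in $\pi\otimes_kL$, where $\pi$ is the finite dimensional space of $\SL_2(\QQ_p)$-invariants in $\Hom(N,k)$. Then $x$ is $k$-valued, and $\bar\rho$ is irreducible because $\rho$ is. But $\pi$ is Eisenstein by Ihara's lemma (\cite{Rib84}), a contradiction.

If $\rho_p$ is reducible then $\Delta(\rho_p)$ is trianguline. Also $\Pi$ is a quotient of some $\PS^{\cont}(\delta_1,\delta_2)$, so $J_{\delta_1}(\Pi_x)\neq0$ and $\rho$ has finite slope.

If $\rho_p$ is irreducible, then every constituent of $\Pi_x$ of infinite dimension is $\Pi(\rho_p)$, and in particular $\Pi\cong\Pi(\rho_p)$. The functor $J_\delta$ is left exact. It kills characters, because $U=0$ on them. So $J_\delta(\Pi_x)\ne0$ if and only if $J_\delta(\Pi(\rho_p))\neq0$. By Theorem \ref{thm:jacquet} and Lemma \ref{lem:robba}.2, this holds if and only if $\R(\delta)$ is the first step of a triangulation of $\Delta(\rho_p)$. Finally, by Lemma \ref{lem:robba}.2 two distinct triangulations would split $\Delta(\rho_p)$, and then $\rho_p$ would be reducible.
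\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:cor}]
We must show that $\rho$ is pro-modular. Let $R$ be the universal pseudodeformation ring of $\bar\rho$, with ramification allowed in a finite set containing $p$ and the primes where $\rho$ ramifies. It suffices to show that each irreducible component of $\mathrm{Spec}\,R$ lies in $\mathrm{Spec}\,\TT$ for some tame level.

In case (a), every $\overline{\QQ}_p$-point of $R$ is pro-modular by \cite[Theorem 1.2.3]{Eme11}, which rests on \cite{Boc01}. The ring $R$ is flat over $\ZZ_p$ by \cite[Theorem 1.2.7]{Zha25}. The $\overline{\QQ}_p$-points of a component are not covered by countably many proper closed subsets, so one tame level works for the whole component. In case (b), modular points are Zariski dense in $\mathrm{Spec}\,R$ by \cite[Theorem 1.2.1]{Zha25}, and their tame conductors are bounded.
\end{proof}

\begin{thebibliography}{BHHMS21}

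\bibitem[AIP18]{AIP18} F. Andreatta, A. Iovita and V. Pilloni. Le halo spectral. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018), 603--655.

\bibitem[Bel23]{Bel23} R. Bellovin. Galois representations over pseudorigid spaces. \emph{J. Th\'eor. Nombres Bordeaux} 35 (2023).

\bibitem[Bel24a]{Bel24a} R. Bellovin. Cohomology of $(\varphi,\Gamma)$-modules over pseudorigid spaces. \emph{Int. Math. Res. Not.} (2024), 2999--3051.

\bibitem[Bel24b]{Bel24b} R. Bellovin. Modularity of trianguline Galois representations. \emph{Forum Math. Sigma} 12 (2024), e3.

\bibitem[BR22]{BR22} L. Berger and S. Rozensztajn. Decompletion of cyclotomic perfectoid fields in positive characteristic. \emph{Ann. H. Lebesgue} 5 (2022), 1261--1276.

\bibitem[BR24]{BR24} L. Berger and S. Rozensztajn. Super-H\"older vectors and the field of norms. \emph{Algebra Number Theory} 19, no. 1, 195--211.

\bibitem[B\"oc01]{Boc01} G. B\"ockle. On the density of modular points in universal deformation spaces. \emph{Amer. J. Math.} 123 (2001).

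\bibitem[BIP23]{BIP23} G. B\"ockle, A. Iyengar and V. Pa\v{s}k\=unas. On local Galois deformation rings. \emph{Forum Math. Pi} 11 (2023).

\bibitem[BHHMS21]{BHHMS} C. Breuil, F. Herzig, Y. Hu, S. Morra and B. Schraen. Conjectures and results on modular representations of $\GL_n(K)$ for a $p$-adic field $K$. arXiv:2102.06188.

\bibitem[Che14]{Che14} G. Chenevier. The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings. In \emph{Automorphic Forms and Galois Representations}, vol. 1, Cambridge, 2014.

\bibitem[Col10]{Col10} P. Colmez. Repr\'esentations de $\GL_2(\QQ_p)$ et $(\varphi,\Gamma)$-modules. \emph{Ast\'erisque} 330 (2010), 281--509.

\bibitem[Col14]{Col14} P. Colmez. La s\'erie principale unitaire de $\GL_2(\QQ_p)$: vecteurs localement analytiques. In \emph{Automorphic Forms and Galois Representations}, vol. 1, Cambridge, 2014.

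\bibitem[Col16]{Col16} P. Colmez. Repr\'esentations localement analytiques de $\GL_2(\QQ_p)$ et $(\varphi,\Gamma)$-modules. \emph{Represent. Theory} 20 (2016), 187--248.

\bibitem[CD14]{CD14} P. Colmez and G. Dospinescu. Compl\'et\'es universels de repr\'esentations de $\GL_2(\QQ_p)$. \emph{Algebra Number Theory} 8 (2014).

\bibitem[CDP14]{CDP14} P. Colmez, G. Dospinescu and V. Pa\v{s}k\=unas. The $p$-adic local Langlands correspondence for $\GL_2(\QQ_p)$. \emph{Camb. J. Math.} 2 (2014).

\bibitem[CDP15]{CDP15} P. Colmez, G. Dospinescu and V. Pa\v{s}k\=unas. Irreducible components of deformation spaces: wild $2$-adic exercises. \emph{Int. Math. Res. Not.} (2015).

\bibitem[DdSMS99]{DDMS} J. Dixon, M. du Sautoy, A. Mann and D. Segal. \emph{Analytic pro-$p$ groups}, 2nd edition. Cambridge, 1999.

\bibitem[Dos14]{Dos14} G. Dospinescu. \'Equations diff\'erentielles $p$-adiques et modules de Jacquet analytiques. In \emph{Automorphic Forms and Galois Representations}, vol. 1, Cambridge, 2014.

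\bibitem[Eme06]{Eme06} M. Emerton. Jacquet modules of locally analytic representations of $p$-adic reductive groups I. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 39 (2006).

\bibitem[Eme10]{Eme10} M. Emerton. Ordinary parts of admissible representations of $p$-adic reductive groups I. \emph{Ast\'erisque} 331 (2010).

\bibitem[Eme11]{Eme11} M. Emerton. Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\QQ}$. Preprint, 2011.

\bibitem[JN19]{JN19} C. Johansson and J. Newton. Extended eigenvarieties for overconvergent cohomology. \emph{Algebra Number Theory} 13 (2019), 93--158.

\bibitem[Ked08]{Ked08} K. Kedlaya. Slope filtrations for relative Frobenius. \emph{Ast\'erisque} 319 (2008).

\bibitem[Kis03]{Kis03} M. Kisin. Overconvergent modular forms and the Fontaine--Mazur conjecture. \emph{Invent. Math.} 153 (2003), 373--454.

\bibitem[LXZ12]{LXZ12} R. Liu, B. Xie and Y. Zhang. Locally analytic vectors of unitary principal series of $\GL_2(\QQ_p)$. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 45 (2012).

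\bibitem[Pan22]{Pan22} L. Pan. On locally analytic vectors of the completed cohomology of modular curves. \emph{Forum Math. Pi} 10 (2022), e7.

\bibitem[Pa\v{s}13]{Pas13} V. Pa\v{s}k\=unas. The image of Colmez's Montreal functor. \emph{Publ. Math. IH\'ES} 118 (2013).

\bibitem[PT21]{PT21} V. Pa\v{s}k\=unas and S.-N. Tung. Finiteness properties of the category of mod $p$ representations of $\GL_2(\QQ_p)$. \emph{Forum Math. Sigma} 9 (2021).

\bibitem[Por24]{Po24} G. Porat. Locally analytic vectors and decompletion in mixed characteristic. arXiv:2407.19791.

\bibitem[Por25]{Por25} G. Porat. Solid locally analytic representations in mixed characteristic. arXiv preprint, October 2025.

\bibitem[Rib84]{Rib84} K. Ribet. Congruence relations between modular forms. In \emph{Proceedings of the International Congress of Mathematicians (Warsaw, 1983)}, 1984.

\bibitem[ST03]{ST03} P. Schneider and J. Teitelbaum. Algebras of $p$-adic distributions and admissible representations. \emph{Invent. Math.} 153 (2003).

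\bibitem[Ser62]{Ser62} J.-P. Serre. Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques. \emph{Publ. Math. IH\'ES} 12 (1962).

\bibitem[Zha25]{Zha25} X. Zhang. Modular points and dimensions of Eisenstein deformation spaces. arXiv:2512.21249.

\end{thebibliography}
\end{document}
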